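\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\la}{\langle}
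\newcommand{\ra}{\rangle}

\begin{document}

\title[Strong approximation of polymer overlaps]{Strong Gaussian approximation of replica overlap in directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the replica overlap of the Brownian directed polymer in a Gaussian environment can be coupled to a Brownian motion with drift, with an error of order $T^{\theta_d}$ up to time $T$. The exponent is independent of the temperature and of the covariance, is smaller than $1/2$ in every dimension, and tends to $0$ as $d\to\infty$. This strengthens the central limit theorem of Gu and Komorowski. The main step is to prove the same bound for the fluctuations of the free energy.

\bigskip
\noindent\textsc{Keywords:} directed polymer, KPZ equation, superconcentration, strong approximation.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
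We work in the setting of \cite{GK,RT}. Given a spacetime white noise $\eta$ on $\R_+\times\R^d$ and a nonzero function $0\le\phi\in C_c^\infty(\R^d)$, put
\[
\xi(t,x)=\int_{\R^d}\phi(x-y)\eta(t,y)dy,\qquad R(x)=\int_{\R^d}\phi(x+y)\phi(y)dy.
\]
We write $\PP,\EE$ for the law of the noise and its expectation, and $\E$ for the average over an independent Brownian motion $B$ with $B_0=0$. For $\beta>0$, the partition function is
\[
Z_T=\E\big[e^{\beta\int_0^T\xi(s,B_s)ds-\frac12\beta^2R(0)T}\big],
\]
and $\hat\E_T$ is the expectation under the associated Gibbs measure. The replica overlap is
\[
\cO_T=\int_0^T\hat\E_t^{\otimes2}[R(B_1(t)-B_2(t))]dt.
\]
By \cite{RT}, $T^{-1}\log Z_T$ and its mean converge to a constant $-\gamma=-\gamma(\beta)\le0$. The low temperature regime is the set of $\beta$ with $\gamma(\beta)>0$. Let
\[
\mathsf m=2\gamma\beta^{-2},\qquad \mathsf s^2=8\gamma\beta^{-4}.
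\]
Gu and Komorowski \cite{GK} proved that $(\cO_T-\EE\cO_T)/\sqrt T\Rightarrow N(0,\mathsf s^2)$ in this regime. Here is our main result.

\begin{theorem}\label{t.main}
There are positive numbers $\theta_d$, depending only on $d$, with
\begin{equation}\label{e.theta}
\sup_{d\ge1}\theta_d<\frac12,\qquad \lim_{d\to\infty}\theta_d=0,
\end{equation}
such that the following holds for all $d,\phi,\beta$, with $\theta=\theta_d$. On an extension of the probability space there is a standard Brownian motion $W$ satisfying
\[
\PP\Big(\sup_{t\le T}|\cO_t-\mathsf mt-\mathsf sW_t|>uT^{\theta}\Big)\le C\exp\big(-cu^{1/(1-\theta)}\big)
\]
for all $T\ge2$ and $0\le u\le T^{1-\theta}$. The constants $c,C>0$ depend on $d,\phi,\beta$.
\end{theorem}

\begin{corollary}\label{c.main}
Assume $\gamma>0$, and let $\Phi$ be the standard normal distribution function.
\begin{enumerate}
\item[(i)] $\EE\cO_T=\mathsf mT+O(T^{\theta_d})$ and $\Var\cO_T=\mathsf s^2T+O(T^{1/2+\theta_d})$.
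\item[(ii)] For $T\ge2$,
\[
\sup_{y\in\R}\big|\PP\big(\cO_T-\EE\cO_T\le y\,\mathsf s\sqrt T\big)-\Phi(y)\big|\le CT^{-1/2+\theta_d}\log T.
\]
\item[(iii)] The process $(\cO_t-\mathsf mt)/\mathsf s$ obeys Donsker's invariance principle and Strassen's law of the iterated logarithm.
\item[(iv)] Whenever $\sqrt T\ll x_T\ll T$,
\[
\log\PP\big(\pm(\cO_T-\mathsf mT)>x_T\big)\sim-\frac{x_T^2}{2\mathsf s^2T}.
\]
\end{enumerate}
\end{corollary}

The exponent in (ii) thus approaches the classical Berry--Esseen exponent as the dimension grows. Theorem~\ref{t.main} is deduced from the following estimate on the free energy, which also holds at every temperature.

\begin{theorem}\label{t.free}
There are $\theta_d>0$ satisfying \eqref{e.theta} such that, for all $d,\phi,\beta$, with $\theta=\theta_d$, $T\ge2$ and $0\le u\le T^{1-\theta}$,
\begin{equation}\label{e.free}
\PP\Big(\sup_{t\le T}|\log Z_t+\gamma t|>uT^{\theta}\Big)\le C\exp\big(-cu^{1/(1-\theta)}\big).
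\end{equation}
Moreover, $\Var\log Z_T\le CT^{2\theta}$ and $\EE\hat\E_T|B_T|^2\le CT^{1+\theta}$. In these last two bounds, $C$ can be chosen uniformly for bounded $\beta$.
\end{theorem}

\subsection{Motivation}
The free energy $\log Z_T$ has the one-point law of the KPZ equation with flat initial data and spatially smooth noise. Its fluctuations control those of the overlap, and our interest in improving \cite{GK} comes from two questions about them.

(i) \emph{Is the fluctuation exponent smaller than $1/2$?} The central limit theorem in \cite{GK} rests on the bound $\Var\log Z_T\le CT/\log T$. That bound uses the hypercontractive method of Benjamini, Kalai and Schramm \cite{BKS}, as adapted by Chatterjee \cite{C}; see \cite{AZ} for lattice polymers. It cannot yield a polynomial rate for the overlap. For first passage percolation, the logarithmic barrier was recently broken by Basu, Sidoravicius and Sly \cite{BSS}, who obtained a power saving for rotationally invariant Riemannian models in the plane. See also the subsequent work of Armstrong and Bou-Rabee \cite{AB} on rotationally invariant models. These are the closest results to Theorem~\ref{t.free} that we know. Like them, we compare variances at different scales. We do not use their results, and the symmetry we exploit is the invariance of the noise under shears.

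(ii) \emph{Does the exponent vanish as $d\to\infty$?} This is expected, whether or not there is a finite upper critical dimension, but we know of no earlier proof in the low temperature regime. Theorem~\ref{t.free} gives a positive answer for the present model. It also shows that the wandering exponent is below $3/4$, the bound obtained by Mejane \cite{Me} for a closely related polymer, and that it is at most $1/2+o(1)$ as $d\to\infty$.

The proof of Theorem~\ref{t.free} is by contradiction. We select a length and a boundary condition that nearly maximize the ratio of the variance to $T^{2\theta}$. We show that, with probability bounded below, this polymer can be confined to one deterministic tube at little cost. Shearing the tube produces many nearly independent competitors, which make low values of the free energy unlikely. If $\theta$ is close to $1/2$, this is impossible because the extremal free energy is almost Gaussian. If $d$ is large, the tube is thin in some direction. The competitors then cost almost nothing, and the extremal free energy cannot fluctuate on its own scale.

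Several ingredients have a history. Deducing concentration from cheap independent copies is the idea of Dekking and Host \cite{DH}. The effect of parallel tubes on one of the tails goes back to Kesten \cite{Ke}, and the control of transversal fluctuations by energy fluctuations to Newman and Piza \cite{NP}.

Section~\ref{s.proof} derives Theorem~\ref{t.main} and its corollary from Theorem~\ref{t.free}, which is proved in Section~\ref{s.super}. Section~\ref{s.disc} describes what remains open and applies our bound to another overlap considered in \cite{GK}. Throughout, $b=\beta^2R(0)$, and $\phi$ is supported in $\{|x|\le r_0\}$.

\section{Proof of the main result}\label{s.proof}

As in \cite{GK}, It\^o's formula gives a continuous martingale $M$ with
\begin{equation}\label{e.ito}
\log Z_t=M_t-\tfrac12\la M\ra_t,\qquad \la M\ra_t=\beta^2\cO_t,\qquad 0\le\tfrac{d}{dt}\la M\ra_t\le b.
\end{equation}
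We will trap $\la M\ra_t$ between two hitting times of a Brownian motion with drift.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Extending the probability space if needed, write $M_t=\mathcal B(\la M\ra_t)$ for a Brownian motion $\mathcal B$. Let $V_r=r/2-\mathcal B(r)$, so that $V_{\la M\ra_t}=-\log Z_t$. Let $\tau_j$ be the first time $V$ hits the integer $j\ge0$. The increments $\tau_{j+1}-\tau_j$ are i.i.d., with mean $2$, variance $8$ and a finite exponential moment. By the Koml\'os--Major--Tusn\'ady theorem \cite{KMT}, a further extension carries a Brownian motion $W'$ such that, for all $n\ge2$ and $x\ge0$,
\begin{equation}\label{e.kmt}
\PP\Big(\max_{j\le n}|\tau_j-2j-\sqrt8\,W'_j|>C\log n+x\Big)\le Ce^{-cx}.
\end{equation}

We may assume $u\ge1$. Put $x=uT^\theta\in[T^\theta,T]$, and suppose that $|\log Z_t+\gamma t|\le x$ for all $t\le T$. Set
\[
j_-=\lfloor(\gamma t-x)_+\rfloor,\qquad j_+=\lfloor\gamma t+x\rfloor+1.
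\]
By time $\la M\ra_t$, the process $V$ has reached $j_-$ but not $j_+$. Hence
\[
\tau_{j_-}\le\la M\ra_t\le\tau_{j_+},\qquad |j_\pm-\gamma t|\le x+1.
\]
Outside an event of probability $CTe^{-cx}$, the oscillation of $W'$ is at most $x$ on every subinterval of $[0,(\gamma+2)T]$ of length $x+1$. Combining this with \eqref{e.kmt} and \eqref{e.free}, we obtain
\[
\sup_{t\le T}\big|\beta^2\cO_t-2\gamma t-\sqrt8\,W'_{\gamma t}\big|\le Cx,
\]
except with probability $C\exp(-cu^{1/(1-\theta)})+CTe^{-cx}$. The first term absorbs the second, because $x\ge T^\theta$ and $x\ge u^{1/(1-\theta)}$. Take $W_t=\gamma^{-1/2}W'_{\gamma t}$ if $\gamma>0$, and $W=W'$ otherwise. Rescaling $u$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
Denote by $\Xi_T$ the supremum in Theorem~\ref{t.main}. Integrate its tail up to level $T$, and use $\Xi_T\le CT+\mathsf s\sup_{t\le T}|W_t|$ above that level. This gives $\|\Xi_T\|_2\le CT^\theta$, and (i) follows.

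For (ii), take $u=C\log T$ and use (i). The same choice, with the Borel--Cantelli lemma along $T=2^j$, gives $\Xi_T=O(T^\theta\log T)$ almost surely. This implies (iii).

Finally, for each $\delta>0$ and large $T$,
\[
\PP(\Xi_T>\delta x_T)\le C\exp\big(-cT(\delta x_T/T)^{1/(1-\theta)}\big).
\]
Since $1/(1-\theta)<2$ and $x_T\ll T$, the exponent is much larger than $x_T^2/T$. Thus (iv) follows from the Gaussian tail of $W_T$.
\end{proof}

\section{Polynomial superconcentration}\label{s.super}

For a compact time interval $I$ and a finite nonzero measure $\pi$ on $C(I;\R^d)$, define
\[
H_I(\omega)=\beta\int_I\xi(r,\omega_r)dr,\qquad F(\pi)=\log\int e^{H_I(\omega)}\pi(d\omega).
\]
We always use a jointly measurable version of $H_I$. Write $\hat\E_\pi$ for the Gibbs expectation and $\Q_\pi=\EE\hat\E_\pi$ for the averaged Gibbs measure. The core of this section is a variance bound that is uniform in the boundary conditions.

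\begin{proposition}\label{p.var}
There is a universal $\theta_*\in(\frac14,\frac12)$, and for each $\theta\in(0,\frac14]$ an integer $d(\theta)$, with the following property. Suppose that $\theta=\theta_*$, or that $\theta\le\frac14$ and $d\ge d(\theta)$. Then
\[
\Var F(\pi)\le N_0^2|I|^{2\theta}
\]
for every interval $I$ and every mixture $\pi$ of Brownian bridges on $I$. The constant $N_0$ depends only on $d,\theta$ and upper bounds for $b,r_0$.
\end{proposition}

In Sections~\ref{s.blocks}--\ref{s.copies} we fix $\theta_0\in(0,\frac14]$ and let $\theta\in[\theta_0,\frac12)$. The constants $c,C$ in those sections depend \emph{only on $\theta_0$}.

\subsection{Resampling time blocks}\label{s.blocks}
Let $\F_r$ be the filtration of the noise, and put $F=F(\pi)$ and $\cM_r=\EE[F\,|\,\F_r]$. The Malliavin derivative of $F$ at $(r,y)$ is $\beta\hat\E_\pi\phi(\omega_r-y)$. By the Clark--Ocone formula, $\cM$ is continuous and $\la\cM\ra$ has a density bounded by $b$. In particular,
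\begin{equation}\label{e.apriori}
\Var F(\pi)\le b|I|.
\end{equation}

For a set of times $D$, let $\cE_D$ and $\cG_D$ be the $\sigma$-fields of the noise inside and outside $D$. For a random variable $Y$, let $Y^D$ be its value after the noise in $D$ is replaced by an independent copy.

If $J=[s,t]\subset I$, let $\pi_J$ be the marginal of $e^{H_{I\setminus J}}\pi$ on $C(J;\R^d)$. This measure is $\cG_J$-measurable, and $F(\pi)=F(\pi_J)$. By independence,
\begin{equation}\label{e.incr}
\Delta_J:=\cM_t-\cM_s=\EE\big[F-\EE[F\,|\,\cG_J]\,\big|\,\F_t\big].
\end{equation}

The \emph{dyadic} subintervals of $I$ are those obtained by repeated halving, including $I$ itself. A \emph{$\delta$-set} is a union of at most two dyadic subintervals of length $\delta|I|$. We call $\pi$ \emph{$\sigma$-regular} if
\[
\Var(F\,|\,\cG_J)\le\sigma^2(|J|/|I|)^{2\theta}\quad\text{a.s., for every dyadic }J\subset I.
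\]
In this case $\pi_J$ is almost surely $\sigma(|J|/|I|)^\theta$-regular for each dyadic $J$.

\begin{lemma}\label{l.tail}
Let $\pi$ be $\sigma$-regular and $\bar F=(F-\EE F)/\sigma$. For $\lambda\in\R$, $u\ge0$ and $p\ge1$,
\begin{equation}\label{e.tail}
\begin{gathered}
\log\EE e^{\lambda\bar F}\le C(1+|\lambda|^{1/\theta}),\\
\PP(|\bar F|>u)\le C\exp(-cu^{1/(1-\theta)}),\qquad\|\bar F\|_p\le Cp^{1-\theta}.
\end{gathered}
\end{equation}
For every $\delta$-set $D$,
\begin{equation}\label{e.stab0}
\PP(|F-F^D|>u\sigma)\le C\exp\big(-c(u\delta^{-\theta})^{1/(1-\theta)}\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $I=[0,T]$, and let $Q=\la\cM\ra/\sigma^2$ and $A=(1-2^{-2\theta})^{-1}$. If $r/T$ is a dyadic rational, then $[r,T]$ is a union of dyadic intervals of distinct lengths. By \eqref{e.incr} and Jensen's inequality,
\[
\EE[Q_T-Q_r\,|\,\F_r]\le A.
\]
Continuity extends this to every $r$. The identity $(Q_T-Q_r)^j=j\int_r^T(Q_T-Q_v)^{j-1}dQ_v$ and induction give $\EE Q_T^j\le j!A^j$. By Cauchy--Schwarz against an exponential martingale,
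\[
\EE e^{\lambda\bar F}\le\big(\EE e^{2\lambda^2Q_T}\big)^{1/2}\le\sqrt2\qquad\text{if }4A\lambda^2\le1.
\]

For general $\lambda$, let $K$ be the least power of two with $4A\lambda^2K^{-2\theta}\le1$. Apply the last bound to $\pi_J$ for each of the $K$ dyadic intervals of length $T/K$. By \eqref{e.incr} and Jensen's inequality, each $e^{\lambda\Delta_J/\sigma}$ has conditional mean at most $\sqrt2$ given the past. Thus $\EE e^{\lambda\bar F}\le2^{K/2}$, which is the first bound in \eqref{e.tail}. The other two follow from it by Chernoff's bound.

For \eqref{e.stab0}, resample the intervals $J$ of $D$ one at a time and apply \eqref{e.tail} to $\pi_J$.
\end{proof}

We also need an elementary inequality. For any real random variable $Y$, any $s\in\R$, $u,p>0$ and $n\ge1$,
\begin{equation}\label{e.cond}
\EE\big[\PP(Y\le s\,|\,\cE_D)^n\big]\le\big(\PP(Y\le s+u)+p\big)^n+p^{-1}\PP(|Y-Y^D|>u).
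\end{equation}
Indeed, $Y^D$ is independent of $\cE_D$ and has the law of $Y$. So on the event where $\PP(Y\le s\,|\,\cE_D)$ exceeds $\PP(Y\le s+u)+p$, we have $\PP(|Y-Y^D|>u\,|\,\cE_D)>p$. Markov's inequality gives \eqref{e.cond}. The same proof works with $\{Y>s\}$ and $\{Y>s-u\}$ in place of $\{Y\le s\}$ and $\{Y\le s+u\}$.

\subsection{Shears and transversal fluctuations}
We will impose constraints on a coordinate of the path at finitely many times, so we enlarge the class of measures accordingly. Let $\ba=(a_1,\dots,a_d)$ be a vector of nonnegative integers, and $|\ba|=\sum_ia_i$. The \emph{pins} of coordinate $i$ are the $2^{a_i}+1$ equally spaced times in $I$, endpoints included. We say that $\pi$ has \emph{depth} $\ba$ if, given the values of all coordinates at their pins, the pieces between consecutive pins are independent one-dimensional Brownian bridges.

Mixtures of Brownian bridges have depth $0$. If $\pi$ has depth $\ba$ and $J$ is dyadic of length $2^{-j}|I|$, the Markov property shows that $\pi_J$ has depth $((a_i-j)_+)_{i\le d}$.

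For a continuous, piecewise linear $\psi:I\to\R^d$, let $\pi^\psi$ be the image of $\pi$ under $\omega\mapsto\omega+\psi$, and let $\ell_\psi(\omega)=\int_I\dot\psi\cdot d\omega$. The shear $\eta(r,y)\mapsto\eta(r,y+\psi_r)$ preserves the law of the noise, so $F(\pi^\psi)$ has the law of $F(\pi)$. If each $\psi^i$ vanishes at the pins of coordinate $i$, the Cameron--Martin formula gives
\begin{equation}\label{e.CM}
\pi^\psi=\exp\big(\ell_\psi-\tfrac12\|\dot\psi\|_{L^2}^2\big)\pi.
\end{equation}
Write $\omega^{i,J}$ for the difference between $\omega^i$ and its chord on $J$, that is, the affine function agreeing with $\omega^i$ at the endpoints of $J$.

\begin{lemma}\label{l.shear}
Let $\pi$ be $\sigma$-regular and of depth $\ba$, with $\sigma\ge\max(4,d)$.
\begin{enumerate}
\item[(i)] If \eqref{e.CM} holds for all real multiples of $\psi$, and $2\le p\le\sigma$, then
\[
\|\ell_\psi\|^2_{L^p(\Q_\pi)}\le Cp^{1-\theta}\sigma\|\dot\psi\|^2_{L^2}.
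\]
\item[(ii)] If $J$ has no pin of coordinate $i$ in its interior, then for $w>0$,
\[
\Q_\pi\Big(\sup_J|\omega^{i,J}|>w\Big)\le C(|J|\sigma/w^2)^2.
\]
\item[(iii)] If exactly $m\ge2$ coordinates have $a_i=0$, then for each $r\in I$,
\[
\frac1m\sum_{i:\,a_i=0}\Q_\pi|\omega^{i,I}_r|\le Cm^{-\theta/2}\sqrt{|I|\sigma}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Normalize $\|\dot\psi\|_{L^2}=1$. For $v>0$, put
\[
\Gamma=|F(\pi^{v\psi})-F(\pi)|+|F(\pi^{-v\psi})-F(\pi)|.
\]
The three free energies have the same law, so $\|\Gamma\|_p\le Cp^{1-\theta}\sigma$ by \eqref{e.tail}. By \eqref{e.CM}, $\hat\E_\pi e^{v|\ell_\psi|}\le2e^{v^2/2+\Gamma}$. Hence the Gibbs probability that $v|\ell_\psi|$ exceeds $v^2/2+\Gamma+1+x$ is at most $e^{-x}$, and
\[
v\big(\hat\E_\pi|\ell_\psi|^p\big)^{1/p}\le v^2/2+\Gamma+1+p.
\]
Take the $L^p(\PP)$ norm and choose $v^2=p^{1-\theta}\sigma$.

(ii) The increment of $\omega^{i,J}$ between times $r$ and $r'$ equals $\ell_\psi$ for a function $\psi$ supported in $J$, directed along coordinate $i$, with $\|\dot\psi\|^2_{L^2}\le|r-r'|$. Use (i) with $p=4$ and Kolmogorov's chaining estimate.

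(iii) The sum of the $|\omega^{i,I}_r|$ is a maximum over $2^m$ choices of signs. Each signed sum is of the form $\ell_\psi$ with $\|\dot\psi\|^2_{L^2}\le m|I|$. The $L^m$ norm of the maximum is at most twice the largest $L^m$ norm. By (i), it is therefore at most $Cm^{1-\theta/2}\sqrt{|I|\sigma}$.
\end{proof}

The factor $m^{-\theta/2}$ in (iii) is the source of the gain in high dimension. To pass from these bounds to free energies, we use that for any set of paths $\cA$,
\begin{equation}\label{e.restr}
\PP\big(F(\pi)-F(1_\cA\pi)>1\big)\le2\Q_\pi(\cA^c).
\end{equation}
This is Markov's inequality, since the difference equals $-\log\hat\E_\pi1_\cA$.

\subsection{A nearly extremal polymer}\label{s.extremal}
Fix an integer $k\ge1$ and a number $\rho>0$, to be chosen in Section~\ref{s.copies}. Given $T_0$, let $N$ be the least constant such that
\begin{equation}\label{e.N}
\Var F(\pi)\le N^2|I|^{2\theta}2^{|\ba|/k}
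\end{equation}
for all $|I|\le T_0$, all $\ba$, and all $\pi$ of depth $\ba$ on $I$. It is finite by \eqref{e.apriori}.

We will obtain a contradiction when $N$ is \emph{large}. This always means that $N$ exceeds a threshold depending only on $\theta_0,k,\rho,d$ and upper bounds for $b,r_0$. The threshold does not depend on $T_0$, so this will prove Proposition~\ref{p.var}.

Since $2^{2\theta-1}<1$, we can choose $T\le T_0$ and a measure $\pi$ of some depth $\ba$ on $I=[0,T]$ such that $F=F(\pi)$ satisfies
\begin{equation}\label{e.ext}
\Var F\ge2^{2\theta-1}\sigma^2,\qquad\sigma^2:=N^2T^{2\theta}2^{|\ba|/k}.
\end{equation}
Multiplying $\pi$ by a constant, we assume $\EE F=0$. By \eqref{e.N}, $\pi$ is $\sigma$-regular. For large $N$, \eqref{e.apriori} forces $T\ge1$, and hence $\sigma\ge N$.

Suppose that $j$ coordinates have $a_i>0$. Applying \eqref{e.incr} and \eqref{e.N} to the two halves of $I$ gives $\Var F\le2^{1-2\theta-j/k}\sigma^2$. Consequently,
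\begin{equation}\label{e.few}
\#\{i:a_i>0\}\le2(1-2\theta)k.
\end{equation}
Also, $\EE F^2\ge\sigma^2/2$ and $\EE F^4\le C\sigma^4$ imply $\EE F_+=\EE F_-\ge c\sigma$. By the Paley--Zygmund inequality, there is $\eps=\eps(\theta_0)>0$ such that
\begin{equation}\label{e.spread}
\PP(F\ge3\eps\sigma)\ge2\eps,\qquad\PP(F\le-3\eps\sigma)\ge2\eps.
\end{equation}

We now divide the paths into tubes. Choose a coordinate $X=\omega^i$ with $a_i=0$, and set
\[
w=\rho\sqrt{T\sigma}.
\]
For large $N$ we have $w\ge r_0$. Consider the grid $2^{-k}T\Z\cap I$ and the two sets of paths
\begin{align*}
\cA&=\{|\omega^{i,I}|\le w\text{ at every grid time}\},\\
\cA^\circ&=\{\textstyle\sup_J|\omega^{i,J}|\le w\text{ for each of the $2^k$ grid intervals }J\}.
\end{align*}
For a \emph{cell} $z=(z_0,z_1)\in\Z^2$, let $\pi_z$ be the restriction of $\pi$ to
\[
\cA\cap\{\lfloor X_0/w\rfloor=z_0,\ \lfloor X_T/w\rfloor=z_1\}.
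\]
We discard the cells with $\pi_z=0$. For a nonempty set $\cS$ of cells, put
\[
\pi_\cS=\sum_{z\in\cS}\pi_z,\qquad Y_\cS=F(1_{\cA^\circ}\pi_\cS),\qquad Y_z=Y_{\{z\}}.
\]
Let $h_z$ be the affine function on $I$ going from $z_0w$ to $z_1w$. Paths contributing to $Y_z$ satisfy $|X-h_z|\le3w$. Hence $Y_z$ depends only on the noise in the \emph{tube}
\[
\{(r,y):r\in I,\ |y_i-h_z(r)|\le4w\}.
\]

Each $\pi_\cS$ has the depth obtained from $\ba$ by replacing $a_i$ with $k$. By \eqref{e.N}, it is $\sqrt2\,\sigma$-regular. Apply Lemma~\ref{l.shear}(ii) on each grid interval, and then \eqref{e.restr}. This gives, uniformly in $\cS$,
\begin{equation}\label{e.q}
\PP\big(F(\pi_\cS)-Y_\cS>1\big)\le q:=C2^{-k}\rho^{-4}.
\end{equation}
With \eqref{e.stab0}, it follows that for large $N$, every $\delta$-set $D$ and every $u\ge\eps/2$,
\begin{equation}\label{e.stab}
\PP(|Y_\cS-Y_\cS^D|>u\sigma)\le C\exp\big(-c(u\delta^{-\theta})^{1/(1-\theta)}\big)+2q.
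\end{equation}

\subsection{One tube is competitive}
The endpoints under $\pi$ may be spread over arbitrarily many cells. The next lemma shows that \eqref{e.spread} nevertheless singles out one of them.

\begin{lemma}\label{l.loc}
There are $\alpha,q_0>0$, depending only on $\theta_0$, with the following property. If $q\le q_0$, $\Q_\pi(\cA^c)\le\eps/4$ and $N$ is large, then some cell $z$ satisfies
\[
\PP(Y_z>-\eps\sigma)\ge\alpha.
\]
\end{lemma}

We use two inequalities for product probability spaces.

\smallskip
\noindent(BK) Suppose that finitely many events $E_z$ depend on prescribed sets $U_z$ of coordinates. The probability that $L$ of them occur, with pairwise disjoint sets $U_z$, is at most $\PP(\bigcup_zE_z)^L$.

\smallskip
\noindent(LW) Suppose that there are $K+1$ coordinates, indexed by $0\le j\le K$, and that $E_j$ does not depend on coordinate $j$. Then $\PP(\bigcap_jE_j)\le\prod_j\PP(E_j)^{1/K}$.

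\smallskip
For finite spaces, (BK) follows by iterating the van den Berg--Kesten--Reimer inequality \cite{Re}. The general case follows by approximating each $E_z$ with an event determined by finite partitions of the coordinates in $U_z$. The bound (LW) is the Loomis--Whitney inequality for product measures \cite{Fi}.

\begin{proof}[Proof of Lemma~\ref{l.loc}]
We first turn the sum over cells into a maximum. Let $g_z$ be independent standard Gumbel variables, independent of the noise, and put
\[
G_z=Y_z+g_z,\qquad G_\cS=\max_{z\in\cS}G_z.
\]
Write $G$ for the maximum over all cells. Given the noise, $G_\cS-Y_\cS$ is a standard Gumbel variable. For large $N$, its absolute value exceeds $\eps\sigma/4$ with probability at most $q$. Thus \eqref{e.stab} gives, for every $\cS$ and every $\delta$-set $D$,
\begin{equation}\label{e.stabG}
\PP(|G_\cS-G_\cS^D|>\eps\sigma)\le Ce^{-c\delta^{-\theta_0}}+4q.
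\end{equation}
If instead we resample the family $(g_z)$, the corresponding probability is at most $2q$. Taking $q_0\le\eps/4$, we also obtain from \eqref{e.restr}, \eqref{e.spread} and \eqref{e.q} that
\begin{equation}\label{e.spreadG}
\PP(G>\eps\sigma)\ge\eps,\qquad\PP(G\le-\eps\sigma)\ge\eps.
\end{equation}
Let $L$ be a large power of two, and define
\[
n_*=\lfloor e^{L^3}\rfloor,\qquad K=L^{\lceil4/\theta_0\rceil},\qquad\cN=\{z:G_z>0\}.
\]

\smallskip
\emph{Step 1: $\cN$ is rarely large.} If $|\cN|>n_*$, then $\cN$ contains $L^{L^2}$ cells at mutual $\ell^\infty$ distance at least $24L$. For two such cells, $|h_z-h_{z'}|\ge24Lw$ at one endpoint of $I$. Their tubes meet only at times when $|h_z-h_{z'}|\le8w$. These times form an interval of length at most $T/L$, possibly empty. It is contained in a union $D$ of two adjacent dyadic intervals of length $T/L$.

Color each pair of cells by such a set $D$. There are at most $L$ colors. By Ramsey's theorem, $L$ of the cells have tubes that are pairwise disjoint outside one common set $D$.

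Condition on $\cE_D$ and apply (BK). For a finite family of cells, the coordinates are the $g_z$ and the noise in the atoms of the partition generated by the tubes outside $D$. A monotone limit then covers all cells. Using \eqref{e.cond} with $p=\eps/2$, followed by \eqref{e.stabG} and \eqref{e.spreadG}, we get
\begin{equation}\label{e.many}
\begin{aligned}
\PP(|\cN|>n_*)&\le\sum_D\EE\big[\PP(G>0\,|\,\cE_D)^L\big]\\
&\le L\Big[(1-\eps/2)^L+\frac2\eps\big(Ce^{-cL^{\theta_0}}+4q\big)\Big].
\end{aligned}
\end{equation}

\smallskip
\emph{Step 2: a high cell survives resampling.} View the randomness as $K+1$ independent blocks. Block $0$ is $(g_z)$, and blocks $1,\dots,K$ are the noise in the dyadic intervals of length $T/K$. A superscript $j$ indicates that block $j$ has been resampled. Consider the event
\[
\big\{|\cN^j|\le n_*,\text{ and some }z\notin\cN^j\text{ has }G_z>\eps\sigma\big\}.
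\]
Independently of everything else, form $\cS$ by retaining each cell with probability $1/(n_*+1)$. On the displayed event, $\cS$ contains such a cell $z$ and avoids $\cN^j$ with conditional probability at least $1/(e(n_*+1))$. When this happens, $G_\cS>\eps\sigma$ and $G_\cS^j\le0$. By \eqref{e.stabG}, the displayed event has probability at most $e(n_*+1)(Ce^{-cK^{\theta_0}}+4q)$.

Define $B_z=\{z\in\cN,\ |\cN|\le n_*\}$. We have shown that, except with probability
\[
\nu:=\PP(|\cN|>n_*)+e(n_*+1)\big(Ce^{-cK^{\theta_0}}+4q\big),
\]
the event $B_z$ holds after resampling block $j$, simultaneously for all $z$ with $G_z>\eps\sigma$. By \eqref{e.many} and $K^{\theta_0}\ge L^4$, we can fix $L$, and then $q_0$, so that $2(K+1)\nu\le\eps/2$.

\smallskip
\emph{Step 3: a cell that survives cannot be too rare.} Let $E_{z,j}$ be the event that the conditional probability of $B_z$, given all blocks except $j$, is at least $1/2$. Then $\PP(E_{z,j})\le2\PP(B_z)$.

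Apply Markov's inequality to Step 2, conditionally on the original blocks. Outside an event of probability $2(K+1)\nu$, every cell with $G_z>\eps\sigma$ satisfies all the events $E_{z,j}$, $0\le j\le K$. Now \eqref{e.spreadG}, (LW) and $\sum_z\PP(B_z)\le n_*$ give
\[
\frac\eps2\le\sum_z\big(2\PP(B_z)\big)^{1+1/K}\le2n_*\Big(2\sup_z\PP(G_z>0)\Big)^{1/K}.
\]
Therefore some cell has $\PP(G_z>0)\ge2\alpha$, with $\alpha>0$ depending only on $\theta_0$. Decrease $q_0$ so that $q_0\le\alpha$. Since $\PP(g_z>\eps\sigma)\le q$, the lemma follows.
\end{proof}

\subsection{Parallel copies of the tube}\label{s.copies}

\begin{lemma}\label{l.copies}
Let $z$ be a cell, $n\ge1$ an integer, and $\delta\le1/4$ a negative power of two. Put
\[
D=[0,\delta T]\cup[(1-\delta)T,T],\qquad\Lambda=200n^2\rho^2/\delta.
\]
For all $s\in\R$ and $u,p>0$,
\[
\PP\big(F\le(s-\Lambda)\sigma\big)\le\big(\PP(Y_z\le(s+u)\sigma)+p\big)^n+p^{-1}\PP(|Y_z-Y_z^D|>u\sigma).
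\]
\end{lemma}

\begin{proof}
For $1\le j\le n$, let $\psi_j$ be the shift along coordinate $i$ that vanishes at $0$ and $T$, equals $9jw$ outside $D$, and is linear on both components of $D$. Let $\pi^j=(1_{\cA^\circ}\pi_z)^{\psi_j}$.

By \eqref{e.CM}, the density of $\pi^j$ with respect to $\pi$ at $\omega+\psi_j$ is $\exp(\ell_{\psi_j}(\omega)+\frac12\|\dot\psi_j\|^2_{L^2})$ if $\omega$ contributes to $Y_z$, and zero otherwise. For such $\omega$ we have $|X-h_z|\le3w$, while the affine function $h_z$ contributes nothing to $\ell_{\psi_j}$. The exponent is thus at most
\[
\frac{108nw^2+81n^2w^2}{\delta T}\le\Lambda\sigma.
\]
It follows that $F\ge\max_jF(\pi^j)-\Lambda\sigma$.

The shifted tubes are disjoint outside $D$, so the $F(\pi^j)$ are independent given $\cE_D$. A shear of the noise acts separately on each time slice. Hence $\PP(F(\pi^j)\le s\sigma\,|\,\cE_D)$ has the same law as $\PP(Y_z\le s\sigma\,|\,\cE_D)$. By H\"older's inequality,
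\[
\PP\big(F\le(s-\Lambda)\sigma\big)\le\EE\big[\PP(Y_z\le s\sigma\,|\,\cE_D)^n\big].
\]
Apply \eqref{e.cond}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.var} in high dimension]
Let $\theta=\theta_0\le1/4$, and take $\eps,\alpha,q_0$ as above. We choose the parameters in the following order.
\begin{enumerate}
\item Choose $n$ with $(1-\alpha/2)^n\le\eps/2$.
\item Choose $\delta$ so that the first term on the right of \eqref{e.stab}, at $u=\eps$, is at most $\alpha\eps/4$.
\item Choose $\rho$ so small that $\Lambda\le\eps$.
\item Choose $k$ so large that $q\le\min(q_0,\alpha\eps/8)$.
\end{enumerate}
All four depend only on $\theta$.

Suppose that $N$ is large. By \eqref{e.few}, there are $m\ge d-2k$ coordinates with $a_i=0$. Lemma~\ref{l.shear}(iii) and a union bound over the grid show that one of them can be chosen as $X$ so that
\[
\Q_\pi(\cA^c)\le C2^km^{-\theta/2}\rho^{-1}.
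\]
This is at most $\eps/4$ once $d$ exceeds a threshold $d(\theta)$. Let $z$ be the cell provided by Lemma~\ref{l.loc}. Lemma~\ref{l.copies}, with $s=-2\eps$, $u=\eps$ and $p=\alpha/2$, gives
\[
\PP(F\le-3\eps\sigma)\le(1-\alpha/2)^n+\frac2\alpha\Big(\frac{\alpha\eps}4+2q\Big)\le\frac{3\eps}2.
\]
This contradicts \eqref{e.spread}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.var} in arbitrary dimension]
Take $\theta_0=1/4$, so that $c,C,\eps,\alpha,q_0$ are universal. We will choose $\rho,n,\delta,u,k,\theta$ in that order. Suppose that $N$ is large.

We first show that $F$ is almost Gaussian when $\theta$ is close to $1/2$. Split $I$ into $K$ equal dyadic intervals $J=[s,t]$, where $K$ is the least power of two above $(1-2\theta)^{-1}$. Regularity, \eqref{e.incr} and \eqref{e.tail} give
\[
\sigma^{-2}\sum_J\EE[\Delta_J^2\,|\,\F_s]\le K^{1-2\theta},\qquad\sigma^{-4}\sum_J\EE\Delta_J^4\le CK^{1-4\theta}.
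\]
By \eqref{e.ext}, the first sum has mean at least $2^{2\theta-1}$. As $\theta\uparrow1/2$, it therefore tends to $1$ in $L^1$, while the second sum tends to $0$. The martingale central limit theorem under Lyapunov's condition \cite[Chapter 3]{HH} yields
\begin{equation}\label{e.gauss}
\sup_x|\PP(F\le x\sigma)-\Phi(x)|\le e(\theta),\qquad e(\theta)\to0\text{ as }\theta\uparrow\tfrac12.
\end{equation}
The function $e$ is universal, because the preceding bounds hold along any sequence of choices of the other data.

We require $2(1-2\theta)k<1$. Then $\ba=0$ by \eqref{e.few}, and we take $X=\omega^1$. Lemma~\ref{l.shear}(ii) gives $\Q_\pi(\cA^c)\le C\rho^{-4}$ for every $k$. Fix a universal $\rho$ making this at most $\eps/4$, and require $k$ to be large enough that $q\le q_0$.

Let $z$ be the cell from Lemma~\ref{l.loc}. Since $F(\pi_z)\ge Y_z$ and $\Var F(\pi_z)\le2\sigma^2$, Chebyshev's inequality gives $\EE F(\pi_z)\ge-C_1\sigma$ with $C_1$ universal. Let $u\ge1$, and require also $u^{1/(1-\theta)}\ge u^2/2$. By \eqref{e.tail}, \eqref{e.q} and \eqref{e.stab}, there are universal $c_2,C_2>0$ such that
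\begin{align*}
\PP\big(Y_z\le-(C_1+1+u)\sigma\big)&\le C_2e^{-c_2u^2}+q,\\
\PP(|Y_z-Y_z^D|>u\sigma)&\le C_2e^{-c_2u^2\delta^{-1/4}}+2q
\end{align*}
for every $\delta$-set $D$. Fix $n$ and $\delta$ with $c_2n\ge4$ and $c_2(\delta^{-1/4}-1)\ge4$. Then $C_3=C_1+1+\Lambda$ is universal. Apply Lemma~\ref{l.copies} with $s=-(C_1+1+2u)$ and $p=e^{-c_2u^2}$, and use \eqref{e.gauss}. We obtain
\begin{equation}\label{e.contra}
\Phi(-C_3-2u)\le\big((C_2+1)e^{-c_2u^2}+q\big)^n+C_2e^{-4u^2}+2qe^{c_2u^2}+e(\theta).
\end{equation}

With $q$ and $e(\theta)$ replaced by zero, the right side is at most $Ce^{-4u^2}$. The left side is $\exp(-2u^2+O(u))$. Fix $u$ so large that the left side exceeds $2Ce^{-4u^2}$. Next take $k$ large, which makes $q$ small. Finally take $\theta=\theta_*$ close enough to $1/2$ to meet the two requirements on $\theta$ and to make \eqref{e.contra} false. All these choices are universal, and the contradiction completes the proof.
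\end{proof}

\subsection{From the variance to the free energy}
Constants may now depend on $d,\phi,\beta$. Proposition~\ref{p.var} supplies exponents $\vartheta_d>0$ satisfying \eqref{e.theta}. With exponent $\vartheta=\vartheta_d$, every mixture of Brownian bridges on an interval of length $T$ is $N_0T^\vartheta$-regular, so Lemma~\ref{l.tail} applies to it. It remains to control the mean. We use a doubling argument; compare \cite{AZ}.

\begin{lemma}\label{l.mean}
For $T\ge2$, we have $0\le-\gamma T-\EE\log Z_T\le CT^\vartheta\log T$.
\end{lemma}

\begin{proof}
The function $f(T)=\EE\log Z_T$ is superadditive by Jensen's inequality. Hence $f(T)\le-\gamma T$.

For $y\in T^{-1}\Z^d$, let $\square_y=y+[0,1/T)^d$, and let $Z_T(y)$ be the contribution to $Z_T$ from $\{B_T\in\square_y\}$. Then
\[
Z_{2T}=\sum_yZ_T(y)\tilde Z_y,
\]
where $\tilde Z_y$ is the partition function on $[T,2T]$ started from an $\F_T$-measurable probability measure on $\square_y$.

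Moving every starting point to $y$ changes the covariance of the Hamiltonian by at most $\beta^2\sqrt d\,\|\nabla R\|_\infty$. Kahane's comparison inequality \cite{Ka} says that the expected logarithm of a normalized Gaussian partition function decreases when the covariance increases pointwise. Adding an independent Gaussian constant to one Hamiltonian, we deduce that
\[
\EE[\log\tilde Z_y\,|\,\F_T]\le f(T)+C.
\]
With $\lambda=T^{-\vartheta}$, the first bound in \eqref{e.tail} now gives
\[
\EE[\tilde Z_y^\lambda\,|\,\F_T]\le Ce^{\lambda f(T)},\qquad\EE Z_T^\lambda\le Ce^{\lambda f(T)}.
\]

Under the shear $\psi_r=ry/T$, the variable $Z_T(y)$ has the law of $Z_T(0)$ with the additional path weight $\exp(-y\cdot B_T/T-|y|^2/(2T))$. On $\{B_T\in\square_0\}$, this weight is at most $Ce^{-|y|^2/(4T)}$. Since $\lambda\le1$,
\[
e^{\lambda f(2T)}\le\EE Z_{2T}^\lambda\le Ce^{2\lambda f(T)}\sum_ye^{-\lambda|y|^2/(4T)}\le CT^{2d}e^{2\lambda f(T)}.
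\]
Thus $f(2T)\le2f(T)+CT^\vartheta\log T$. Apply this at $2^jT$, divide by $2^{j+1}$, and sum over $j\ge0$. Since $2^{-j}f(2^jT)\to-\gamma T$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.free}]
Choose $\theta_d>\vartheta_d$ still satisfying \eqref{e.theta}. The variance bound is contained in Proposition~\ref{p.var}.

For Wiener measure, \eqref{e.CM} holds whenever $\psi_0=0$. Apply the proof of Lemma~\ref{l.shear}(i), with $p=2$ and $\psi$ linear along each coordinate in turn. This gives $\EE\hat\E_T|B_T|^2\le CT^{1+\vartheta}$. Both constants are uniform for bounded $\beta$, because $N_0$ is.

For \eqref{e.free}, we may assume that $T$ is large and $x=uT^\theta\in[T^\theta,T]$. Use \eqref{e.tail} and Lemma~\ref{l.mean} at integer times. By \eqref{e.ito}, the oscillation of $\log Z$ on a unit interval has a Gaussian tail. A union bound gives
\[
\PP\Big(\sup_{t\le T}|\log Z_t+\gamma t|>x\Big)\le CT\exp\big(-cT(x/T)^{1/(1-\vartheta)}\big).
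\]
The quantity $T(x/T)^{1/(1-\vartheta)}$ is at least $T^{(\theta-\vartheta)/(1-\vartheta)}$, so the prefactor $T$ can be absorbed. It is also at least $T(x/T)^{1/(1-\theta)}=u^{1/(1-\theta)}$, which proves \eqref{e.free}.
\end{proof}

\section{Further discussion}\label{s.disc}

Our exponents are not sharp, and we have not computed a numerical value of $\theta_*$. In $d=1$, KPZ universality predicts that the exponent in \eqref{e.free} can be taken arbitrarily close to $1/3$. We do not prove this. Section~\ref{s.proof} shows that any exponent for which \eqref{e.free} holds is also valid in Theorem~\ref{t.main}. The argument relies on exact shear invariance, so it does not cover lattice polymers.

Gu and Komorowski also asked whether their central limit theorem holds for the overlap under a single Gibbs measure,
\[
\mathscr O_T(\beta)=\int_0^T\hat\E_T^{\otimes2}[R(B_1(t)-B_2(t))]dt.
\]
Theorem~\ref{t.free} shows that this quantity behaves differently from $\cO_T$. On average over $\beta$, its standard deviation exceeds $\sqrt T$ by a power of $T$.

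\begin{proposition}
If $0<\beta_1<\beta_2$ and $\gamma(\beta_1)<\gamma(\beta_2)$, there is $c>0$ such that, for all large $T$,
\[
\int_{\beta_1}^{\beta_2}\sqrt{\Var\mathscr O_T(\beta)}\,d\beta\ge cT^{1-\theta_d}.
\]
\end{proposition}

\begin{proof}
Following Comets and Neveu \cite{CN}, treat $\tau=\beta^2$ as a time variable. Replace $\beta\eta$ by a Brownian family of white noises $\eta_\tau$, so that $\eta_\tau$ has the law of $\sqrt\tau\,\eta$. Let $Z(\tau)$ and $O(\tau)$ be the resulting partition function and overlap $\mathscr O_T$. It\^o's formula in $\tau$ gives
\[
\log Z(\tau)=\mathcal L_\tau-\frac12\int_0^\tau O(r)dr,
\]
where $\mathcal L$ is a martingale with $d\la\mathcal L\ra_\tau=O(\tau)d\tau$.

Divide $[\beta_1^2,\beta_2^2]$ into $n$ equal intervals, and let $v_j$ be the variance of the increment of $\mathcal L$ on the $j$th one. Since $0\le O\le R(0)T$, we have $v_j\le CT/n$. Taking expectations in the last display gives
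\[
\sum_jv_j\sim2T\big(\gamma(\beta_2)-\gamma(\beta_1)\big).
\]
Hence $\sum_j\sqrt{v_j}\ge c\sqrt{nT}$ for large $T$.

On each interval, center the increment of the decomposition and use the triangle inequality in $L^2$, together with the variance bound in Theorem~\ref{t.free}. Summing over the intervals yields
\[
\frac12\int_{\beta_1^2}^{\beta_2^2}\sqrt{\Var O(\tau)}\,d\tau\ge c\sqrt{nT}-CnT^{\theta_d}.
\]
Take $n=\lfloor\delta T^{1-2\theta_d}\rfloor$ with a small constant $\delta>0$, and substitute $\tau=\beta^2$.
\end{proof}

Thus a bound $\Var\mathscr O_T\le CT$ cannot hold uniformly on such an interval of temperatures. The proposition does not decide whether $\mathscr O_T$ has a Gaussian limit in distribution at a given $\beta$, because its variance may be carried by rare environments.

\end{document}
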